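\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\usepackage{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}

\title[Norm rigidity for arithmetic orthogonal groups]{Norm rigidity for cocompact arithmetic orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be a non-degenerate quadratic space of dimension at least $6$ over a number field, with Witt index at least $2$ at some place of a finite set $S$. We prove that every conjugation-invariant norm on an $S$-arithmetic subgroup of $O(V)$ is either discrete or precompact. This dichotomy is a metric strengthening of Margulis's normal subgroup theorem. It was discovered by Polterovich, Shalom, and Shem-Tov for $\SL_n(\Z)$, using bounded generation by elementary matrices. We allow $V$ to be anisotropic, and obtain what are, to our knowledge, the first cocompact lattices of higher rank with this property. In particular, it holds for every lattice in $\SO(p,q)$ when $p,q\geq 2$ and $p+q\geq 7$ is odd. The proof replaces elementary matrices with reflection factorizations, which are controlled by Wall's parametrization of the orthogonal group.
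\end{abstract}

\maketitle

A \emph{conjugation-invariant norm} on a group $\Lambda$ is a map $\nu\colon\Lambda\to[0,\infty)$ such that: (1) $\nu(g)=0$ if and only if $g=1$; (2) $\nu(g^{-1})=\nu(g)$ and $\nu(gh)\leq\nu(g)+\nu(h)$; (3) $\nu(hgh^{-1})=\nu(g)$. Such a norm appears whenever $\Lambda$ embeds in a group with a bi-invariant metric, for instance a unitary group with the operator norm, or a group of Hamiltonian diffeomorphisms with Hofer's metric \cite{BIP}. The norm is \emph{discrete} if it is bounded away from $0$ on the non-trivial elements, and \emph{precompact} if the completion of $\Lambda$ is compact. Polterovich, Shalom, and Shem-Tov \cite{PSS} showed that every norm on $\SL_n(\Z)$, $n\geq3$, is of one of these two kinds, and called this the \emph{dichotomy property}. For a residually finite group, it implies that every infinite normal subgroup has finite index. Margulis's theorem gives the latter conclusion for all lattices in simple Lie groups of higher rank, so two questions arise: Does the dichotomy also hold for cocompact lattices? Which compact groups appear as completions?

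The proof in \cite{PSS}, and its extension to $\SL_2$ over rings with infinitely many units \cite{Trost}, rely on bounded generation by elementary matrices. A cocompact lattice has no unipotent elements, and it is not boundedly generated \cite{CRRZ}. The closest earlier result in the cocompact case is due to Avni and Meiri \cite{AMwidth}. Assuming the Generalized Riemann Hypothesis, they bound the widths of conjugacy classes in many anisotropic spin groups of dimension at least $17$. Their bound degenerates for elements that approach the identity at a compact real place, and it does not give the dichotomy as it stands.

We prove the dichotomy, unconditionally, for every $S$-arithmetic subgroup of $O(V)$, where $\dim V\geq 6$ and $V$ has Witt index at least $2$ at some place of $S$ (\Cref{thm:main}). We also show that the identity component of a compact completion always comes from the real places where $V$ is definite. The theorem covers the standard cocompact lattices in $\SO(p,q)$ down to real rank $2$, and it is false in real rank $1$.

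In the first part of the paper, we study the factorizations of an isometry into $\dim V$ reflections. As explained by McCammond and Paolini \cite{MP}, these are the triangular bases of a single bilinear form, the Wall form \cite{Wall}. We deduce that nearby factorizations are joined by small rotations of planes, uniformly over all primes (\Cref{sec:wall}). Over a field, the principle that relations among reflections come from planes is classical \cite{Becken}; see also \cite{BW}.

In the second part, we apply this to a non-discrete norm. We show that reflections depend continuously on their roots in the adelic topology (\Cref{sec:continuity}). The argument is Kneser's, from the congruence subgroup problem \cite{Kneser}, with the number of conjugates counted; an effective version of it is also used in \cite{AMmodel}. As in \cite{Serre, Kneser, AMwidth}, the outcome is a central extension of a compact adelic group. Here its kernel is not known to be locally compact, or even to have continuous characters, so the usual computations of the metaplectic kernel do not apply. We use the moves of the first part to prove directly that the extension is compact (\Cref{sec:extensions}). As an application, we obtain a dichotomy for uniformly bounded representations on arbitrary Banach spaces.

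\section{Wall forms and planar moves}
\label{sec:wall}

In this section, we describe how the reflection factorizations of an isometry are related to one another. Let $(V,Q)$ be a non-degenerate quadratic space of dimension $n$ over a field of characteristic $0$, with polar form $\beta(u,w)=Q(u+w)-Q(u)-Q(w)$. If $Q(x)\neq0$, the reflection in $x$ is
\[ r_x(u)=u-\frac{\beta(u,x)}{Q(x)}\,x. \]
A \emph{root} is a vector $x$ with $Q(x)=1$. By a \emph{factorization} of $f\in O(V)$ we mean a basis $(x_1,\dots,x_n)$ of $V$, consisting of roots, such that $f=r_{x_1}\dotsm r_{x_n}$. If $\Pi\subseteq V$ is a non-degenerate plane, we let the abelian group $\SO(\Pi)$ act trivially on $\Pi^\perp$.

\begin{definition}[Wall form]
Let $f\in O(V)$ be such that $1-f$ is invertible. Its \emph{Wall form} is $\chi_f(u,w)=\beta\big((1-f)^{-1}u,w\big)$.
\end{definition}

This is a non-degenerate bilinear form with $\chi_f(u,u)=Q(u)$. We need the following case of Wall's parametrization and factorization theorems.

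\begin{theorem}[{\cite{Wall}, \cite[Theorems 1.6 and 2.2]{MP}}]\label{thm:wall}
A basis of roots $(x_1,\dots,x_n)$ is a factorization of $f$ if and only if $1-f$ is invertible and $\chi_f(x_i,x_j)=0$ for all $i<j$.
\end{theorem}

In particular, for any factorization of $f$ we have
\begin{equation}\label{eq:tail}
\<x_i,\dots,x_n\>=\{w\in V\mid \chi_f(x_k,w)=0\text{ for all }k<i\}.
\end{equation}

We use two operations on a factorization $x=(x_1,\dots,x_n)$. The first one brings the $i$-th entry to the front by Hurwitz moves:
\[ \tau_i(x)=(r_{x_1}\dotsm r_{x_{i-1}}x_i,\ x_1,\dots,x_{i-1},x_{i+1},\dots,x_n). \]
It is an automorphism of the variety of bases of roots, and it preserves the product of the reflections. The second one is the following.

\begin{definition}[Planar move]\label{def:move}
Let $i<j$, suppose that $\<x_i,x_j\>$ is non-degenerate, and let $h\in\SO(\<x_i,x_j\>)$. The \emph{planar move} with rotation $h$ replaces $x_i$ with $x_i'=hx_i$, $x_j$ with $x_j'=hx_j$, and $x_k$ with $x_k'=r_{x_j'}r_{x_j}x_k$ for $i<k<j$. The other entries are unchanged.
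\end{definition}

A planar move also preserves the product. Indeed, $h$ commutes with $r_{x_i}r_{x_j}$, and so
\begin{equation}\label{eq:move}
r_{x_i}\dotsm r_{x_j}=r_{x_i}r_{x_j}\prod_{i<k<j}r_{r_{x_j}x_k}
=r_{x_i'}r_{x_j'}\prod_{i<k<j}r_{r_{x_j}x_k}=r_{x_i'}\dotsm r_{x_j'}.
\end{equation}
Note that this computation uses only the relations $r_x^2=1$, $r_xr_yr_x=r_{r_xy}$, and $r_{hx_i}r_{hx_j}=r_{x_i}r_{x_j}$.

Suppose now that the base field is a number field $K$, and let $S$ be a finite set of places containing the archimedean ones. For the rest of the section, we consider families of vectors, planes, and isometries indexed by the primes $p\notin S$, the $p$-th member being defined over the completion $K_p$. All operations are performed one prime at a time.

\begin{definition}[Boxes]
Let $y$ be a $K$-point of a $K$-variety $Y$, and choose affine coordinates around $y$. A \emph{box} about $y$ is a set of the form
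\[ \Big\{(y_p)\in\prod_{p\notin S}Y(K_p)\ \Big|\ y_p\equiv y \bmod p^{m_p}\text{ for all }p\Big\}, \]
where $m_p\geq1$ for all $p$ and $m_p=1$ for almost all $p$.
\end{definition}

Boxes are compact in the product topology. We say that a family is \emph{near} $y$ if it lies in a sufficiently small box about $y$. Thus, ``if $a$ is near $a_0$, then $b$ is near $b_0$'' means that every box about $b_0$ is reached by taking a suitable box about $a_0$. The following two facts will be used freely.
\begin{itemize}
\item A rational map $\varphi$ over $K$ that is regular at $y$ sends points near $y$ to points near $\varphi(y)$. Indeed, it preserves congruences modulo $p$ for almost all $p$, and it is continuous at the remaining primes. In particular, nearness does not depend on the coordinates.
\item If $\varphi$ is a morphism of smooth varieties with surjective differential at $y$, then every point near $\varphi(y)$ is the image of a point near $y$. This is Hensel's lemma for almost all $p$, and the implicit function theorem for the remaining primes.
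\end{itemize}
For example, a scalar near $1$ has a unique square root near $1$. A vector $u$ near a root can therefore be \emph{normalized} to the nearby root $u/\sqrt{Q(u)}$.

Fix a basis of roots $\eta=(\eta_1,\dots,\eta_n)$ defined over $K$, and let $f_0=r_{\eta_1}\dotsm r_{\eta_n}$.

\begin{lemma}\label{lem:existence}
Let $f$ be an isometry near $f_0$, and let $x_1$ be a root near $\eta_1$. Then $f$ has a factorization $(x_1,x_2,\dots,x_n)$ near $\eta$, depending continuously on $f$ and $x_1$.
\end{lemma}

\begin{proof}
The form $\chi_f$ is near $\chi_{f_0}$, for which $\eta$ is a triangular basis with diagonal entries $1$. Suppose that $x_1,\dots,x_{j-1}$ have been constructed. The matrix of $\chi_f$ on these vectors is unitriangular. Therefore there is a unique $u\in\eta_j+\<x_1,\dots,x_{j-1}\>$ with $\chi_f(x_i,u)=0$ for all $i<j$, and $u$ is near $\eta_j$. Let $x_j$ be the normalization of $u$. The resulting basis is a factorization of $f$ by \Cref{thm:wall}.
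\end{proof}

\begin{theorem}[Local connectivity]\label{thm:connectivity}
Suppose that all planes $\<\eta_i,\eta_j\>$ with $i<j$ are non-degenerate. Let $x$ and $y$ be factorizations of the same isometry, both near $\eta$. Then $y$ is obtained from $x$ by $\binom n2$ planar moves, in which all rotations are near $1$ and all intermediate factorizations are near $\eta$.
\end{theorem}

\begin{proof}
Suppose that we have already arranged $x_k=y_k$ for all $k<i$. By \cref{eq:tail}, we can write $y_i=a_ix_i+\dots+a_nx_n$. Here $a_i$ is near $1$ and the other coefficients are near $0$. For $j\geq i$, let $u_j$ be the normalization of $a_ix_i+\dots+a_jx_j$. Then $u_i=x_i$ and $u_n=y_i$.

For $j=i+1,\dots,n$ in this order, perform a planar move in positions $i$ and $j$. Before the move, these positions hold $u_{j-1}$ and the original $x_j$, because the previous moves did not touch position $j$. The root $u_j$ lies in the plane $\<u_{j-1},x_j\>$, which is near $\<\eta_i,\eta_j\>$ and hence non-degenerate. We use the rotation $h=r_{u_{j-1}+u_j}\,r_{u_{j-1}}$. It belongs to $\SO(\<u_{j-1},x_j\>)$, it is near $1$, and it sends $u_{j-1}$ to $u_j$.

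After these $n-i$ moves, the first $i$ entries agree with those of $y$, and we proceed with $i+1$. The whole procedure consists of a fixed finite number of rational operations and normalizations, and it does nothing when $x=y=\eta$. Therefore all factorizations stay near $\eta$.
\end{proof}

\section{Arithmetic orthogonal groups}
\label{sec:arithmetic}

In this section, we choose a convenient arithmetic group and collect the classical results that we need. From now on, $(V,Q)$ is a non-degenerate quadratic space over $K$ such that
\begin{equation}\label{eq:hypothesis}
n=\dim V\geq6,\quad\text{and $V$ has Witt index at least $2$ at a place $v_0\in S$.}
\end{equation}
Let $R$ be the ring of $S$-integers of $K$, and let $T$ be the set of real places where $V$ is definite. A subgroup of $O(V)$ is \emph{$S$-arithmetic} if it is commensurable with $O(L)$ for some (equivalently, every) $R$-lattice $L$ in $V$. The spinor norm is denoted by $\theta$, with the convention that $\theta(r_x)$ is the square class of $Q(x)$. We write $O'(V)$ for its kernel on $\SO(V)$, and $O'(L)=O(L)\cap O'(V)$. At a real place, $O'(V_v)$ is the identity component of $O(V_v)$.

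By weak approximation, there is a non-singular vector $\xi\in V$ with the following properties: $\xi^\perp$ has Witt index at least $2$ at $v_0$; at every real place, the sign of $Q(\xi)$ occurs at least $n/2$ times in the signature. (If $v_0$ is real, the second property implies the first.) Rescale $Q$ so that $\xi$ is a root. By Witt's theorem, $x^\perp$ has Witt index at least $2$ at $v_0$ for every root $x\in V$. By the Hasse--Minkowski theorem, $\xi^\perp$ contains a root $\xi'$. Fix a lattice $L$ containing $\xi$ and $\xi'$, with $Q(L)\subseteq R$, and define
\begin{align*}
\Gamma^+&=O'(L), & \Gamma&=\Gamma^+\cup r_\xi\Gamma^+,\\
G^+&=G_T\times\prod_{p\notin S}O'(L_p), & G&=G^+\cup r_\xi G^+,
\end{align*}
where $G_T=\prod_{v\in T}\SO(V_v)$. Then $\Gamma$ is $S$-arithmetic, and it embeds diagonally in the compact metrizable group $G$. Fix a bi-invariant metric $d$ on $G$.

Let $X=G\xi$. The reflection $r_{\xi'}\in\Gamma$ fixes $\xi$, so $\Gamma\xi=\Gamma^+\xi$ and $X=G^+\xi$. In particular, $X$ is a product of local orbits. For every $x\in X$, we have $r_x\in G$.

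Let $U$ be a non-degenerate quadratic space over $K$, of dimension at least $4$, which is isotropic at $v_0$. We use the following facts.
\begin{enumerate}[(F1)]
\item\label{F:strong} The group $O'(U)$ is dense in the restricted product of the groups $O'(U_v)$ over $v\neq v_0$ \cite[Theorem 7.12]{PR}. In particular, $\Gamma$ is dense in $G$.
\item\label{F:quadric} Let $a\in K^\times$. If the quadric $\{z\in U\mid Q(z)=a\}$ has points over every completion, then its $K$-points are dense in its adelic points away from $v_0$ \cite{CX}.
\item\label{F:spinor} The spinor norms of $\SO(U)$ are the classes that are positive at every real place where $U$ is definite \cite[101:8]{OM}.
\item\label{F:margulis} Every $S$-arithmetic subgroup of $\SO(V)$ is finitely generated and Zariski dense \cite{PR}, and its infinite normal subgroups have finite index \cite{Margulis}.
\item\label{F:real} Let $H$ be a connected semisimple Lie group with finite center and no compact factors. There is $k$ such that, whenever $g$ normally generates $H$, every element of $H$ is a product of at most $k$ conjugates of $g^{\pm1}$ \cite{KLM}.
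\item\label{F:finite} Let $\Omega$ be the spinor kernel of a non-degenerate $n$-dimensional quadratic space over $\F_q$, with $q$ odd and large. Then $\Omega$ is quasisimple, and its universal central extension is the corresponding spin group \cite{Steinberg}. There is $k$, depending only on $n$, such that every element of this spin group is a product of exactly $k$ conjugates of any given non-central element \cite{EGH}.
\end{enumerate}

\section{Continuity of reflections}
\label{sec:continuity}

In this section, we show that a non-discrete norm cannot tell apart the reflections in two adelically close roots. It is convenient to work with \emph{pseudo-norms}, which are defined as conjugation-invariant norms, except that they may vanish on non-trivial elements. Every pseudo-norm satisfies $\nu([a,b])\leq2\min\{\nu(a),\nu(b)\}$, where $[a,b]=aba^{-1}b^{-1}$.

\begin{definition}
A pseudo-norm $\nu$ on a subgroup of $O(V)$ has \emph{small elements} if $\inf\{\nu(g)\mid g\neq\pm1\}=0$.
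\end{definition}

\begin{lemma}\label{lem:dense}
Let $\nu$ be a pseudo-norm on $\Gamma$ with small elements. For every $\epsilon>0$, the set $\{g\in\Gamma^+\mid\nu(g)<\epsilon,\ d(g,1)<\epsilon\}$ is Zariski dense in $\SO(V)$.
\end{lemma}

\begin{proof}
Let $g_0\neq\pm1$ have very small pseudo-norm. Since $\SO(V)$ is connected and its centralizer is $\{\pm1\}$, the condition $[g_0,h]\neq\pm1$ holds on a non-empty Zariski open set of elements $h$. By \ref{F:strong}, the elements of $\Gamma^+$ in any neighborhood of $1\in G$ are Zariski dense. So there is a non-central element $g_1=[g_0,h]\in\Gamma^+$ for which both $\nu(g_1)$ and $d(g_1,1)$ are as small as we wish.

Let $C$ be the conjugacy class of $g_1$ in the algebraic group $\SO(V)$. The Zariski closure of $C^k$ is irreducible. If it has the same dimension as the closure of $C^{k+1}$, then it is stable under multiplication by $CC^{-1}$, which generates $\SO(V)$. Therefore $C^m$ is dense for $m=\dim\SO(V)$. By \ref{F:margulis}, the products of $m$ conjugates of $g_1$ under $\Gamma^+$ are also dense.
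\end{proof}

For $g\in\SO(V)$, write $y_i=g^i\xi$ and $c=\beta(y_0,y_1)$. We call $g$ \emph{generic} if the Gram matrices of $(y_0,y_1)$, $(y_0,y_2)$, and $(y_0,y_1,y_2)$ are invertible, and $\beta(y_0,y_3)\neq-c$. This is a Zariski open condition. It is satisfied, over the algebraic closure, by a cyclic permutation of three orthogonal roots that include $\xi$.

Fix a generic $g\in\Gamma^+$. An \emph{edge} is a pair in the $\Gamma^+$-orbit of $(y_0,y_1)$. If $(x,y)$ is an edge, then $y$ is the image of $x$ under a conjugate of $g$. Let $P$ be a non-empty finite set of primes outside $S$ such that every prime $p\notin S\cup P$ is odd, does not divide $4-c^2$, and has $L_p$ unimodular. We call these primes \emph{good}. Let $\Sigma$ consist of $P$ and all real places other than $v_0$. In the next two lemmas, \emph{close} means close at all places of $\Sigma$.

\begin{lemma}\label{lem:edges}
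Let $x,y\in L$ be roots with $\beta(x,y)=c$. If $(x,y)$ is sufficiently close to $(y_i,y_{i+1})$ for some $i\in\{0,1,2\}$, then it is an edge.
\end{lemma}

\begin{proof}
After applying $g^{-i}$, we may assume that $i=0$. Let $\Pi=\<y_0,y_1\>$. It is a non-degenerate plane, and $\Pi^\perp$ is isotropic at $v_0$ because it is a hyperplane of $\xi^\perp$.

For $v\in\Sigma$, the orbit map from $\SO(V_v)$ to the variety of pairs with the given Gram matrix is a submersion. So there is an element $h_v$ close to $1$ that sends $(y_0,y_1)$ to $(x,y)$. We have $h_v\in O'(V_v)$, and $h_v\in O'(L_v)$ if $v\in P$. At a good prime $p$, both pairs span unimodular orthogonal summands of $L_p$. By cancellation \cite[92:3]{OM}, some $h_p\in O(L_p)$ sends the first pair to the second. The spinor norm of $h_p$ is the class of a unit \cite[92:5]{OM}, and $\Pi_p^\perp\cap L_p$ represents all units. After composing with reflections of this lattice, we may assume that $h_p\in O'(L_p)$.

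By Witt's theorem, some $h\in\SO(V)$ sends $(y_0,y_1)$ to $(x,y)$. If $\Pi^\perp$ is definite at a real place $v$, then $v\in\Sigma$ and $h_v^{-1}h\in\SO(\Pi_v^\perp)$, so $\theta(h)$ is positive at $v$. By \ref{F:spinor}, we can multiply $h$ by an element of $\SO(\Pi^\perp)$ to obtain $\theta(h)=1$. Now $h^{-1}h_p\in O'(\Pi_p^\perp)$ for all $p\notin S$. By \ref{F:strong}, there is $k\in O'(\Pi^\perp)$ such that $hk\in O(L_p)$ for all $p\notin S$. Then $hk\in\Gamma^+$ sends $(y_0,y_1)$ to $(x,y)$.
\end{proof}

\begin{lemma}\label{lem:three}
Every root $x\in L$ that is sufficiently close to $y_3$ has the form $\delta\xi$, where $\delta$ is a product of three conjugates of $g$ under $\Gamma^+$.
\end{lemma}

\begin{proof}
We construct roots $x',y\in L$, close to $y_2$ and $y_1$ respectively, such that
\[ \beta(\xi,y)=\beta(y,x')=\beta(x',x)=c. \]
Then $(\xi,y)$, $(y,x')$, and $(x',x)$ are edges by \Cref{lem:edges}, which proves the statement.

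\emph{Step 1: construction of $x'$.} We also require that $x'\not\equiv-\xi\bmod p$ for every good prime $p$. Write $x'=\frac c2x+z$, with $z\in x^\perp$. The equation to solve is $Q(z)=1-c^2/4$, whose right-hand side is non-zero.

At the places of $\Sigma$, there are solutions with $x'$ close to $y_2$. This follows from the implicit function theorem, because $y_2$ and $y_3$ are linearly independent. At the other places of $S$, the space $x^\perp$ is isotropic, so there are solutions. At a good prime $p$, the lattice $x^\perp\cap L_p$ is unimodular, so it represents the unit $1-c^2/4$. Since $z\not\equiv-z\bmod p$, one of these two solutions gives $x'\not\equiv-\xi$.

Note that $x'\equiv-\xi\bmod p$ forces $p$ to divide $\beta(\xi,x)+c$. This element is non-zero, because $x$ is close to $y_3$ and $g$ is generic. So the additional requirement concerns only finitely many primes, and \ref{F:quadric} yields $x'$.

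\emph{Step 2: construction of $y$.} The plane $\Pi=\<\xi,x'\>$ is close to $\<y_0,y_2\>$, so it is non-degenerate. The two linear conditions on $y$ determine its component in $\Pi$. The component $z\in\Pi^\perp$ must satisfy an equation $Q(z)=a$, and $a\neq0$ because $\<y_0,y_1,y_2\>$ is non-degenerate and $x'$ is close to $y_2$. The space $\Pi^\perp$ has dimension at least $4$ and is isotropic at $v_0$. By \ref{F:quadric}, it is enough to find local solutions.

At the places of $\Sigma$, there are solutions close to $y_1$, because $y_0,y_1,y_2$ are linearly independent. Every other place of $S$ is $v_0$, complex, or non-archimedean, and there $\Pi^\perp$ represents all non-zero scalars.

Let $p$ be a good prime. We have $L_p=R_p\xi\perp L'$, where $L'$ is unimodular of rank at least $5$. Write $x'=b\xi+w$ with $b\in R_p$ and $w\in L'$, so that $w\neq0$ and $Q(w)=1-b^2$. Setting $y=\frac c2\xi+u$, we need $u\in L'$ such that
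\[ \beta(u,w)=c(1-b),\qquad Q(u)=1-c^2/4. \]
Let $k$ be the largest integer such that $w\in p^kL'$. If $k>0$, then $b\equiv\pm1\bmod p$, and in fact $b\equiv1$ because $x'\not\equiv-\xi$. Then $1+b$ is a unit, so $1-b\in p^kR_p$. Therefore the linear equation has a solution $u_0\in L'$, for any value of $k$.

The reduction of $L'$ modulo $p$ has Witt index at least $2$, so each of its hyperplanes contains a hyperbolic plane. By Hensel's lemma, $w^\perp\cap L'$ contains a unimodular hyperbolic plane $H$. This is an orthogonal summand of $L'$, and it represents all of $R_p$. Changing the $H$-component of $u_0$, we solve the quadratic equation as well.
\end{proof}

\begin{theorem}[Continuity of reflections]\label{thm:continuity}
Let $\nu$ be a pseudo-norm on $\Gamma$ with small elements. For every $\epsilon>0$, there is a neighborhood $\mathcal U$ of $\xi$ in $X$ such that $\nu(r_xr_\xi)<\epsilon$ for all $x\in\Gamma\xi\cap\mathcal U$.
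\end{theorem}

\begin{proof}
Let $T'$ be the set of real places outside $T\cup\{v_0\}$, and let $k$ be the constant of \ref{F:real} for $H=\prod_{v\in T'}O'(V_v)$. If $T'$ is empty, take $k=0$. Set $\epsilon'=\epsilon/(2k+12)$. By \Cref{lem:dense}, there is a generic $g\in\Gamma^+$ with $\nu(g)<\epsilon'$. Apply \Cref{lem:three} to $g$, and translate by $g^{-3}$. We find that every root of $L$ sufficiently close to $\xi$ at $\Sigma=P\cup T\cup T'$ has the form $\delta\xi$ with $\nu(\delta)<6\epsilon'$.

It remains to remove the condition at $T'$. By \Cref{lem:dense}, there is a non-central $g'\in\Gamma^+$ with $\nu(g')<\epsilon'$ and with $d(g',1)$ as small as we wish. It is non-central in every factor of $H$, so it normally generates $H$. Let $x=\gamma\xi$ with $\gamma\in\Gamma^+$. The image of $\gamma^{-1}$ in $H$ is a product of at most $k$ conjugates of $g'^{\pm1}$. By \ref{F:strong}, the conjugating elements can be approximated by elements of $\Gamma^+$. We obtain $\delta'\in\Gamma^+$ such that $\delta'x$ is as close to $\xi$ as we wish at $T'$, and
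\[ \nu(\delta')\leq k\epsilon',\qquad d(\delta',1)\leq k\,d(g',1). \]

If $d(g',1)$ and $\mathcal U$ are small enough and $x\in\mathcal U$, then $\delta'x$ is sufficiently close to $\xi$ also at $P\cup T$. Hence $x=\delta''\xi$ with $\nu(\delta'')<(k+6)\epsilon'$. Finally, $r_xr_\xi=[\delta'',r_\xi]$ has pseudo-norm less than $\epsilon$.
\end{proof}

\section{Central extensions generated by reflections}
\label{sec:extensions}

In this section, we prove that a topological group generated by a continuous family of lifts of the reflections must be compact.

\begin{definition}[Reflection extension]\label{def:extension}
A \emph{reflection extension} consists of a Hausdorff topological group $M$, a continuous homomorphism $\pi\colon M\to G$, and a continuous map $\rho\colon X\to M$ such that:
\begin{enumerate}[(i)]
\item $\pi(\rho(x))=r_x$ and $\rho(x)^2=1$ for all $x\in X$;
\item $m\rho(x)m^{-1}=\rho(\pi(m)x)$ for all $m\in M$ and $x\in X$;
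\item finitely many of the elements $\rho(x)$ generate a dense subgroup of $M$.
\end{enumerate}
\end{definition}

Fix a reflection extension. By (ii) and (iii), the kernel $Z$ of $\pi$ is central. If $C$ is a compact normal subgroup of $M$, then $M$ is compact if and only if $M/C$ is compact, and the map $M/C\to\pi(M)/\pi(C)$ again has central kernel. We are going to divide $M$ by a finite sequence of such subgroups, until a finite group is left.

For $a,b\in\pi(M)$, denote by $z(a,b)\in M$ the commutator of a lift of $a$ and a lift of $b$. It does not depend on the lifts. On any abelian subgroup of $\pi(M)$, the map $z$ takes values in $Z$ and is multiplicative in each variable. If $Y\subseteq M$ is compact, then $Y\times Y\to\pi(Y)\times\pi(Y)$ is a quotient map, so $z$ is continuous on $\pi(Y)\times\pi(Y)$. Finally, if $h\in\pi(M)$, then (ii) gives
\begin{equation}\label{eq:defect}
\rho(hx)\rho(hy)=z(h,r_xr_y)\,\rho(x)\rho(y).
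\end{equation}

We start with the real places.

\begin{lemma}\label{lem:real}
There is a compact normal subgroup $C\subseteq M$ with $\pi(C)=G_T$.
\end{lemma}

\begin{proof}
Fix $v\in T$, and identify the unit sphere $Y$ of $V_v$ with the set of points of $X$ that agree with $\xi$ outside $v$. For $x,y\in Y$, we have $r_xr_y\in\SO(V_v)$.

Let $\Pi\subseteq V_v$ be a plane. Every element of the circle group $A=\SO(\Pi)$ has the form $r_xr_y$ with $x,y\in Y\cap\Pi$, so $z$ is continuous on $A\times A$. If $h\in A$ has finite order, then $z(h,A)=1$ because $A$ is divisible. Such elements are dense, so $z(A,A)=1$. By \cref{eq:defect}, we get $\rho(hx)\rho(hy)=\rho(x)\rho(y)$ for all $x,y\in Y\cap\Pi$ and $h\in A$.

Let $U\subseteq V_v$ be a subspace of dimension $e\geq1$. We claim that every product of elements of $\rho(Y\cap U)$ can be written with at most $e+1$ factors. If $e=1$, there are at most two such elements. They are involutions with central product, so they commute. If $e\geq2$, choose a hyperplane $U'$ of $U$. Any two roots $x,y\in U$ lie in a plane of $U$, and a rotation of this plane moves $y$ into $U'$. Applying this to consecutive factors from right to left, we move all roots except the first one into $U'$. The claim follows by induction.

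Therefore $\rho(Y)$ generates a compact subgroup of $M$. Its intersection $M_v$ with $\pi^{-1}(\SO(V_v))$ is compact, and it maps onto $\SO(V_v)$ by the Cartan--Dieudonn\'e theorem. The normal subgroup $\pi^{-1}(\SO(V_v))=M_vZ$ has the same commutator subgroup as $M_v$. The closure of this commutator subgroup is then compact and normal in $M$, and it maps onto the perfect group $\SO(V_v)$. Let $C$ be the product of these closures over $v\in T$.
\end{proof}

By (ii), the class of $\rho(x)$ modulo $C$ does not depend on the real components of $x$. For the rest of this section, we replace $M$ with $M/C$, and we replace $G$ and $X$ with their projections to the primes outside $S$. The properties of \Cref{def:extension} still hold, and we are in the setting of \Cref{sec:wall}.

A \emph{box subgroup} is a product $N=\prod_{p\notin S}N_p$ contained in $G^+$, where $N_p$ is the principal congruence subgroup of $O(L_p)$ of level $p^{m_p}$, with $m_p\geq1$ for all $p$ and $m_p=1$ for almost all $p$. Every box about $1$ contains a box subgroup. Indeed, $O'(L_p)$ is open in $O(L_p)$, and for odd $p$ it contains every closed subgroup that is a pro-$\ell$ group for the residue characteristic $\ell$. Box subgroups are compact and normal in $G$.

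Since $\Gamma\xi$ is Zariski dense in the quadric of roots, it contains a basis $\eta=(\eta_1,\dots,\eta_n)$ of $V$ such that all planes $\<\eta_i,\eta_j\>$ with $i<j$ are non-degenerate. Let $f_0=r_{\eta_1}\dotsm r_{\eta_n}$. A root near a point of $\Gamma\xi$ is the image of that point under an isometry near $1$, so it belongs to $X$. For a factorization $x$ with entries in $X$, write $\rho(x)=\rho(x_1)\dotsm\rho(x_n)$. By \Cref{lem:existence}, there is a box subgroup $N_0$ contained in the image of the compact set $\rho(X)^{2n}$. In particular, $z$ is continuous on $N_0\times N_0$.

\begin{lemma}\label{lem:planar}
There is a compact subgroup $Z_1\subseteq Z$ such that any two factorizations $x,y$ of the same isometry, both near $\eta$, satisfy $\rho(x)\equiv\rho(y)\bmod Z_1$.
\end{lemma}

\begin{proof}
Fix $i<j$, and let $\Pi=\<\eta_i,\eta_j\>$ and $a_0=r_{\eta_i}r_{\eta_j}$. Consider the compact abelian group $A=N_0\cap\prod_{p\notin S}\SO(\Pi_p)$. For a rational prime $\ell$, the pro-$\ell$ part of $A$ comes only from the primes above $\ell$. It is a closed subgroup of the unit group of an \'etale $\Q_\ell$-algebra of dimension at most $2[K:\Q]$, so it is topologically generated by $4[K:\Q]$ elements. Since this bound does not depend on $\ell$, the whole group $A$ is topologically generated by finitely many elements $h_1,\dots,h_e$.

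The maps $z(\,\cdot\,,a_0)$ and $z(h_l,\,\cdot\,)$ are continuous homomorphisms from $A$ to $Z$. Therefore
\[ Z_{ij}=z(A,a_0)\,z(h_1,A)\dotsm z(h_e,A) \]
is a compact subgroup of $Z$. For fixed $a\in A$, the continuous homomorphism $z(\,\cdot\,,a)$ sends every $h_l$ into $Z_{ij}$. It follows that $z(h,aa_0)\in Z_{ij}$ for all $h,a\in A$.

Now let $(u,w)$ be a pair of roots near $(\eta_i,\eta_j)$, and let $h\in\SO(\<u,w\>)$ be near $1$. Since $\Pi$ is non-degenerate, the orbit map from $\SO(V)$ to the Grassmannian is a submersion at $\Pi$. So some $k\in N_0$ near $1$ sends $\<u,w\>$ to $\Pi$. Then $khk^{-1}\in A$ and $kr_ur_wk^{-1}\in Aa_0$. The element $z(h,r_ur_w)$ is central, so it is unchanged under conjugation by a lift of $k$. Hence it belongs to $Z_{ij}$, and \cref{eq:defect} gives
\[ \rho(hu)\rho(hw)\equiv\rho(u)\rho(w)\bmod Z_{ij}. \]

Let $Z_1$ be the product of all the groups $Z_{ij}$. Modulo $Z_1$, the computation \eqref{eq:move} remains valid with $\rho$ in place of $r$, for every planar move near $\eta$ whose rotation is near $1$. We conclude by \Cref{thm:connectivity}.
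\end{proof}

\begin{lemma}\label{lem:box}
There is a compact normal subgroup $C\subseteq M$ such that $\pi(C)$ is a box subgroup.
\end{lemma}

\begin{proof}
We may divide by $Z_1$, and so assume that $Z_1=1$. For $f$ near $f_0$, define $s(f)=\rho(x)$, where $x$ is any factorization of $f$ near $\eta$. By \Cref{lem:existence,lem:planar}, this is well-defined and continuous, and $\pi(s(f))=f$.

Let $\eta_i'=r_{\eta_1}\dotsm r_{\eta_{i-1}}\eta_i$ be the first entry of $\tau_i(\eta)$. We claim that
\begin{equation}\label{eq:equivariance}
s(r_wr_uf)=\rho(w)\rho(u)\,s(f)
\end{equation}
whenever $f$ is near $f_0$ and $u,w$ are roots near $\eta_i'$. The operation $\tau_i$ preserves $\rho$, so $s$ can also be computed from any factorization near $\tau_i(\eta)$. By \Cref{lem:existence} applied to $\tau_i(\eta)$, the isometry $f$ has such a factorization of the form $(u,x_2,\dots,x_n)$. Then $(w,x_2,\dots,x_n)$ is a factorization of $r_wr_uf$ near $\tau_i(\eta)$, and \cref{eq:equivariance} follows.

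Choose a box subgroup $N'$ and boxes $B_i$ of roots about $\eta_i'$ such that $s$ is defined on $N'f_0$, and \cref{eq:equivariance} holds for all $f\in N'f_0$ and $u,w\in B_i$. Shrink the boxes $B_i$ so that, in addition, $r_wr_u\in N'$ for all $u,w\in B_i$. Let $M_1$ be the closed subgroup generated by all the elements $\rho(w)\rho(u)$, with $u,w\in B_i$ for some $i$. By \cref{eq:equivariance}, left multiplication by these elements preserves the compact set $s(N'f_0)$. Therefore
\[ M_1\subseteq s(N'f_0)\,s(f_0)^{-1}. \]
In particular, $M_1$ is compact and $\pi$ is injective on $M_1$.

Next, let $f$ be near $f_0$, with a factorization $x$ near $\eta$. The root $w_i=r_{\eta_1}\dotsm r_{\eta_{i-1}}x_i$ is near $\eta_i'$, and a telescoping product gives
\[ ff_0^{-1}=(r_{w_1}r_{\eta_1'})(r_{w_2}r_{\eta_2'})\dotsm(r_{w_n}r_{\eta_n'}). \]
Hence $\pi(M_1)$ contains a box subgroup $N$. The inverse of $\pi|_{M_1}$ restricts to a continuous homomorphism $\sigma\colon N\to M$ that lifts the inclusion.

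It remains to achieve normality. Let $m$ be one of the finitely many topological generators given by (iii). The map
\[ h\mapsto m\sigma(h)m^{-1}\cdot\sigma\big(\pi(m)h\pi(m)^{-1}\big)^{-1} \]
is a continuous homomorphism from $N$ to $Z$. Let $Z_2$ be the product of the images of these finitely many homomorphisms. Then $C=\sigma(N)Z_2$ is a compact subgroup normalized by a dense subgroup of $M$. Therefore it is normal, and $\pi(C)=N$.
\end{proof}

\begin{theorem}[Compactness]\label{thm:compact}
In every reflection extension, the group $M$ is compact.
\end{theorem}

\begin{proof}
After dividing by the subgroups given by \Cref{lem:real,lem:box}, we have a homomorphism $\pi\colon M\to G/N$ with central kernel, where $N$ is a box subgroup. We keep the notation $\rho(X)$ for the image of $X$ in the new group $M$. It is a compact set, invariant under conjugation.

Let $\mathcal P$ be the set of primes for which $\Omega_p=O'(L_p)/N_p$ is one of the groups in \ref{F:finite}. It contains almost all primes. For $p\in\mathcal P$, the elements $r_xr_y$, where $x,y\in X$ agree outside $p$, generate a non-central normal subgroup of $\Omega_p$. So $\Omega_p\subseteq\pi(M)$. Let $D_p$ be the commutator subgroup of $\pi^{-1}(\Omega_p)$. It is normal in $M$, and it is a perfect central extension of $\Omega_p$, hence a quotient of the finite spin group. For $p\neq p'$, the commutators between $D_p$ and $D_{p'}$ are central. They are then trivial, because $D_p$ is perfect.

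The reflection $r_\xi$ acts non-trivially on $\Omega_p$ modulo its center. So we can choose $m_p\in D_p$ such that $d_p=[\rho(\xi),m_p]$ is a non-central element of $D_p$. For every finite subset $I\subseteq\mathcal P$, we have
\[ \prod_{p\in I}d_p=\Big[\rho(\xi),\prod_{p\in I}m_p\Big]\in\rho(X)^2. \]
By \ref{F:finite}, every element of $\prod_{p\in I}D_p$ is a product of $k$ conjugates of this element, where $k$ does not depend on $I$. Therefore the subgroup generated by all the groups $D_p$ is contained in $\rho(X)^{2k}$. Its closure $C$ is compact and normal, and $\pi(C)$ contains $\prod_{p\in\mathcal P}\Omega_p$, which has finite index in $G/N$.

It follows that the center of $M/C$ has finite index. By Schur's theorem, the commutator subgroup of $M/C$ is finite. A dense subgroup of $M/C$ is generated by finitely many involutions, so it also has finite abelianization. This dense subgroup is thus finite, and so is $M/C$.
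\end{proof}

\section{Norms on arithmetic groups}
\label{sec:norms}

In this section, we prove the dichotomy and derive some consequences. First we transfer a pseudo-norm from an arbitrary $S$-arithmetic group to $\Gamma$.

\begin{lemma}\label{lem:transfer}
Let $\nu$ be a pseudo-norm with small elements on an $S$-arithmetic subgroup $\Lambda\subseteq O(V)$. There are a finite-index subgroup $\Delta$ of $\Lambda\cap\Gamma$ and a pseudo-norm $\nu'$ on $\Gamma$ with small elements, such that $\nu'\geq\min\{\nu,1\}$ on $\Delta$.
\end{lemma}

\begin{proof}
Let $\Delta\subseteq\Lambda\cap\Gamma^+$ be a finite-index normal subgroup of $\Gamma$, and let $\Delta_0\subseteq\Delta$ be a finite-index normal subgroup of $\Lambda$. For every $g\in\Lambda\setminus\{\pm1\}$, Zariski density yields $h\in\Delta_0$ with $[g,h]\neq\pm1$. So the restriction of $\nu$ to $\Delta$ has small elements. The same holds for each of the pseudo-norms $\nu_t(g)=\nu(tgt^{-1})$ on $\Delta$, where $t\in\Gamma$. There are finitely many of them, since $\nu_t$ only depends on the coset $\Delta t$.

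If two pseudo-norms on $\Delta$ have small elements, then so does their maximum. Indeed, let $a$ be small for the first and $b$ be small for the second. Then $[a,hbh^{-1}]$ is small for both, for every $h\in\Delta$. Suppose that it always belongs to $\{\pm1\}$. By Zariski density and connectedness, it is then constant as $h$ ranges over the algebraic group $\SO(V)$. So $a$ commutes with $b_1b_2^{-1}$ for all conjugates $b_1,b_2$ of $b$. These elements generate $\SO(V)$, and thus $a=\pm1$, which is a contradiction.

Define $\nu'=\min\{1,\max_t\nu_t\}$ on $\Delta$, and $\nu'=1$ on $\Gamma\setminus\Delta$. This is a pseudo-norm on $\Gamma$ with the required properties.
\end{proof}

\begin{theorem}[Norm rigidity]\label{thm:main}
Let $V$ be a non-degenerate quadratic space of dimension at least $6$ over a number field, with Witt index at least $2$ at some place of $S$. Let $\nu$ be a conjugation-invariant pseudo-norm on an $S$-arithmetic subgroup $\Lambda\subseteq O(V)$. Then one of the following holds:
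\begin{enumerate}[(a)]
\item $\inf\{\nu(g)\mid g\neq\pm1\}>0$;
\item the completion of $\Lambda$ is compact, and its identity component is a quotient of $\prod_{v\in T}\Spin(V_v)$.
\end{enumerate}
In particular, every conjugation-invariant norm on $\Lambda$ is discrete or precompact.
\end{theorem}

\begin{proof}
Suppose that (a) fails, and let $\Delta$ and $\nu'$ be as in \Cref{lem:transfer}. Let $E$ be the completion of $\Gamma$ with respect to the norm $g\mapsto\nu'(g)+d(g,1)$. It is a topological group, because the norm is conjugation-invariant. The inclusion of $\Gamma$ in $G$ extends to a continuous homomorphism $\pi\colon E\to G$.

Endow $X$ with a $G$-invariant metric. By \Cref{thm:continuity} and conjugation invariance, the map $x\mapsto r_x$ from $\Gamma\xi$ to $E$ is uniformly continuous. Since $\Gamma\xi$ is dense in $X$, it extends to a continuous map $\rho\colon X\to E$. Properties (i) and (ii) of \Cref{def:extension} hold on $\Gamma$ and $\Gamma\xi$, so by continuity they hold on $E$ and $X$.

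Let $W$ be the subgroup generated by the reflections $r_x$ with $x\in\Gamma\xi$. It is an infinite normal subgroup of $\Gamma$. By \ref{F:margulis}, it has finite index and it is generated by finitely many of these reflections. Its closure $M\subseteq E$ is therefore a reflection extension, and it is compact by \Cref{thm:compact}. Since $M$ has finite index in $E$, the group $E$ is compact.

The identity component $E^\circ$ is contained in $M$, and it maps onto $G^\circ=G_T$ with central kernel. By \ref{F:margulis}, all finite-index subgroups of $\Gamma$ have finite abelianization. So every Lie quotient of $E$ has a semisimple identity component. It follows that $E^\circ$ is an inverse limit of connected semisimple Lie groups that are central extensions of $G_T$. Each of these is a finite cover of $G_T$, and hence $E^\circ$ is a quotient of the universal cover $\prod_{v\in T}\Spin(V_v)$.

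Finally, the closure of $\Delta$ in $E$ is a compact open subgroup. It maps continuously onto the completion of $(\Delta,\nu)$, which has finite index in the completion of $(\Lambda,\nu)$. A continuous surjection of compact groups is surjective on identity components, so (b) holds.
\end{proof}

\begin{example}[Cocompact lattices]
Let $p,q\geq2$ with $p+q\geq6$. The orthogonal group of
\[ x_1^2+\dots+x_p^2-\sqrt2\,(y_1^2+\dots+y_q^2) \]
over $\Z[\sqrt2]$ is a cocompact lattice in $O(p,q)$, and \Cref{thm:main} applies to all its finite-index subgroups. It also applies to $\SO_n(\Z[1/\ell])$, for every $n\geq7$ and every prime $\ell$. In both cases $T$ consists of one place. Pulling back a bi-invariant metric from the compact orthogonal group at this place gives a non-discrete norm whose completion is not profinite. So the identity component in (b) does occur.
\end{example}

\begin{example}[Rank one]
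Let $\Lambda$ be a residually finite countable group with an infinite normal subgroup $\Lambda'$ of infinite index. Restrict to $\Lambda'$ a norm bounded by $1$ that comes from a metrizable profinite group containing $\Lambda$, and extend it by the value $1$ outside $\Lambda'$. The result is neither discrete nor precompact. Cocompact lattices in $\SO(n-1,1)$, $n\geq 3$, have such normal subgroups, being non-elementary hyperbolic groups. So \Cref{thm:main} fails if the Witt index is only assumed to be positive.
\end{example}

\begin{corollary}\label{cor:lattices}
Let $p,q\geq2$, with $p+q$ odd and at least $7$. Every lattice in $\SO(p,q)$ has the dichotomy property.
\end{corollary}

\begin{proof}
The algebraic group $\SO(p,q)$ is adjoint of type $B$, and its forms over number fields are special orthogonal groups of quadratic spaces. By Margulis's arithmeticity theorem \cite{Margulis}, every lattice is an $S$-arithmetic subgroup of some $\SO(V)$. Here $S$ is the set of archimedean places, and $V$ has Witt index $\min\{p,q\}$ at one of them.
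\end{proof}

\begin{corollary}\label{cor:banach}
Let $\Lambda$ be as in \Cref{thm:main}.
\begin{enumerate}[(a)]
\item Every homomorphism from $\Lambda$ to a group with a bi-invariant metric has discrete or precompact image.
\item Let $\varphi$ be a uniformly bounded representation of $\Lambda$ on a complex Banach space. Then either $\varphi(\Lambda)$ is discrete in the operator norm, or it spans a finite-dimensional algebra.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), apply \Cref{thm:main} to the pull-back of the metric. For (b), pass to an equivalent norm for which $\Lambda$ acts by isometries. The operator norm is then a bi-invariant metric on the isometry group. If $\varphi(\Lambda)$ is not discrete, its closure $H$ is compact by (a). By the Peter--Weyl theorem, there is a matrix coefficient $\psi$ of a finite-dimensional representation of $H$ such that the operator $a=\int_H\psi(h)\,h\,dh$ satisfies $\|a-1\|<1$. The translates of $\psi$ span a finite-dimensional space, so the same is true of the operators $ha$ with $h\in H$. Since $a$ is invertible, $H$ spans a finite-dimensional algebra.
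\end{proof}

Our results do not cover all orthogonal groups of higher rank. We have not treated dimension $5$, nor irreducible lattices in products of rank one groups, where the strong approximation argument of \Cref{lem:three} does not apply as written. Beyond orthogonal groups, the main question remains: does every irreducible cocompact lattice in a semisimple Lie group of higher rank with finite center have the dichotomy property?

\end{document}
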